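# Near-optimal aggregation for multiple change-point detection under arbitrary high-dimensional structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** A multivariate change-point method must merge the evidence from its $d$ component sequences into one statistic. Optimal ways of doing so have been derived separately for dense, sparse and other structured changes. We show that one form of aggregation, a maximum of weighted $\chi^2$ statistics calibrated by a union bound, is nearly optimal for every structure. For an arbitrary set of possible changes in $\mathbb R^d$, it attains the minimax detection threshold within a factor $C\sqrt{\log d}$. In particular, a geometric covering quantity determines the threshold within this factor. We also show that a factor of order $\sqrt{\log d/\log\log d}$ is needed in general. As a consequence, we obtain nearly matching necessary and sufficient conditions for estimating the number of changes in the mean or in the linear trend, for every class of changes. The proof rests on an inequality for the inner product of two independent random vectors whose quadratic forms have light tails.

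**Keywords:** Change-point detection; aggregation; minimax testing; scan statistics; piecewise-linear structure.

## 1 Introduction

Panels of economic, epidemiological or genomic measurements are often analysed by cutting them into homogeneous segments. We consider the offline version of this task, in the model
$$X_t=f_t+\epsilon_t,\qquad t=1,\dots,T,\tag{1.1}$$
where $f_t\in\mathbb R^d$ is deterministic and the $\epsilon_t$ are independent $N(0,I_d)$ vectors. A known nonsingular covariance reduces to this case by whitening. The signal is either piecewise constant or continuous and piecewise linear. The number $N$ of change-points and their locations $r_1<\dots<r_N$ are unknown.

For $d=1$ the problem is well understood. Effective methods search for intervals that isolate one change (Fryzlewicz, 2014; Baranowski et al., 2019; Anastasiou and Fryzlewicz, 2022), and the optimal conditions for mean changes are known (Verzelen et al., 2023).

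For $d>1$, each interval yields a vector of contrasts that has to be aggregated. Horváth and Hušková (2012) use the $L_2$ norm, Jirak (2015) the $L_\infty$ norm, and Wang and Samworth (2018) an estimated projection. The Multivariate Isolate-Detect method of Anastasiou and Papanastasiou (2022), which is our starting point, handles changes in the mean and in the slope. It is proved consistent with the $L_\infty$ norm, and it chooses between $L_2$ and $L_\infty$ by an empirical rule. When the changes are described only by their sparsity, minimax aggregation rules are available (Enikeeva and Harchaoui, 2019; Liu et al., 2021; Pilliat et al., 2023). Changes may also occur in overlapping groups, be smooth over a network, or form a matrix of low rank. This leaves a general question: given the set $\Theta$ of changes of interest, how should one aggregate, and how small a change can be found?

On a single interval this is the problem of detecting a Gaussian mean with an arbitrary alternative. Baraud et al. (2003) combine $\chi^2$-type tests by a union bound, and combinations of sum and scan statistics are optimal in particular models (Butucea and Ingster, 2013). Geometric results exist for combinatorial classes (Addario-Berry et al., 2010), for orthosymmetric convex classes (Li and Neykov, 2023; Jia and Polyanskiy, 2025), and for sets satisfying a regularity condition (Abdalla et al., 2026). Lower bounds usually come from the second moment $E\exp\langle\theta,\theta'\rangle$ of a prior (Ingster and Suslina, 2003). A recent preprint (arXiv:2612.47594) shows that optimising such an exponential moment over all priors gives the critical radius up to constants. That result leaves an optimisation over priors to be solved for each class. We know of no earlier work showing that scans of quadratic statistics suffice in general.

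We prove that they do. Choose positive semidefinite matrices $A_1,A_2,\dots$ so that every $\theta\in\Theta$ makes some $\theta^\top A_i\theta$ large, and scan the corresponding $\chi^2$ statistics. If no such choice works at a given amplitude, then no method works at $c/\sqrt{\log d}$ times that amplitude. No symmetry, convexity or boundedness of $\Theta$ is assumed. The statement resembles the Kahn–Kalai conjecture, proved by Park and Pham (2024), in that a union bound locates a threshold up to one logarithm. Related results for planted subgraphs are due to Mossel et al. (2023) and Elimelech and Huleihel (2025).

Section 2 presents the method and the main theorems. Section 3 gives examples and shows that the logarithmic factor is close to best possible. Section 4 concludes. The theorems are proved in the Appendix.

## 2 Methodology and Theory

Throughout, $\ell=\log(ed)$, and $c,C$ are positive universal constants that may change from line to line. We write $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_F$ for the Euclidean, operator and Frobenius norms. The letter $g$ denotes a standard Gaussian vector, and a prime on a random object denotes an independent copy.

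### 2.1 Methodology

A *library* is a finite list $A_1,\dots,A_n$ of nonzero positive semidefinite $d\times d$ matrices. Put
$$\lambda(A,v)=\|A\|_F\sqrt v+\|A\|v,$$
which is the scale of the fluctuations of $g^\top Ag$ at probability $e^{-v}$. For $u\ge1$, we aggregate a contrast vector $y\in\mathbb R^d$ by
$$L_u(y)=\max_{i\le n}\frac{y^\top A_iy-\operatorname{tr}A_i}{\lambda\big(A_i,\,u+2\log(i+1)\big)}\tag{2.1}$$
and declare a change when $L_u(y)>2$. The library $\{I_d\}$ gives $L_2$ aggregation. The library of coordinate projections gives a weighted $L_\infty$ aggregation.

Let $\Theta\subset\mathbb R^d$ be nonempty. We say that a library *covers $\Theta$ at amplitude $\kappa$ and level $u$* if every $\theta\in\Theta$ has an index $i$ with
$$\kappa^2\,\theta^\top A_i\theta\ge\lambda(A_i,u+\log i).\tag{2.2}$$
The *covering radius* $\mathcal R(\Theta,u)\in[0,\infty]$ is the infimum of the amplitudes at which such a library exists. It is nondecreasing in $u$, and $\mathcal R(a\Theta,u)=\mathcal R(\Theta,u)/a$ for $a>0$.

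We treat the two scenarios of Anastasiou and Papanastasiou (2022).

**(S1) Changes in the mean.** Set $m=0$ and $\Delta_r=f_{r+1}-f_r$.

**(S2) Changes in the slope.** Set $m=1$ and $\Delta_r=f_{r+1}-2f_r+f_{r-1}$.

In both, $r$ is a change-point if $\Delta_r\ne0$. For $h=1,2,4,\dots$ and integers $k\ge0$, consider the windows $I=(kh,(k+m+2)h]$ contained in $(0,T]$. Let $B_0,\dots,B_{m+1}$ be the sums of the data over the consecutive blocks of length $h$ in $I$. The contrast is
$$Y_I=\frac{B_1-B_0}{\sqrt{2h}}\ \text{ in (S1)},\qquad Y_I=\frac{B_2-2B_1+B_0}{\sqrt{6h}}\ \text{ in (S2)}.$$
Given a library and an error probability $\alpha$, the procedure has three steps.

1. Flag $I$ if $L_{u_h}(Y_I)>2$, where $u_h=\log\{2T^2/(\alpha h^2)\}$.
2. Go through the flagged windows from shortest to longest, keeping each one that is disjoint from those already kept.
3. Return the number $\hat N$ of kept windows and their midpoints $\hat r_1<\dots<\hat r_{\hat N}$.

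The selection rule follows Baranowski et al. (2019) and Pilliat et al. (2023). Our contribution concerns the aggregation.

### 2.2 Theory

#### 2.2.1 A single window

Suppose that $Y\sim N(\mu,I_d)$. Let $\kappa^*(\Theta,\alpha)$ be the infimum of those $\kappa$ for which some test of
$$\mu=0\qquad\text{against}\qquad\mu\in\{t\theta:\ \theta\in\Theta,\ |t|\ge\kappa\}$$
has both worst-case error probabilities at most $\alpha$.

**Theorem 2.1.** *Let $\Theta\subset\mathbb R^d$ be nonempty, $0<\alpha\le1/4$ and $u=\log(1/\alpha)$. Then*
$$\frac{c}{\sqrt\ell}\,\mathcal R(\Theta,u)\ \le\ \frac{c}{\sqrt\ell}\,\mathcal R(\Theta,u\ell)\ \le\ \kappa^*(\Theta,\alpha)\ \le\ 7\,\mathcal R(\Theta,u).$$
*The upper bound is obtained with tests of the form $L_u(Y)>2$.*

Thus any test can be replaced by a scan (2.1) at the price of a factor $C\sqrt\ell$ in amplitude, or $C\ell$ in sample size. For that price the scan also improves the error probability from $\alpha$ to $\alpha^\ell$.

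#### 2.2.2 Scenarios (S1) and (S2)

Set $r_0=0$ and $r_{N+1}=T$, and let $\delta$ be an integer. The class $\mathcal F(\Theta,\delta,\kappa)$ consists of the signals, with any $N\ge0$, that satisfy the following condition.

**(A)** Consecutive points among $r_0,\dots,r_{N+1}$ are at least $\delta$ apart, and $\delta^{m+1/2}\Delta_{r_j}=t_j\theta_j$ with $\theta_j\in\Theta$ and $|t_j|\ge\kappa$ for $j=1,\dots,N$.

**Theorem 2.2.** *Consider (S1) or (S2). Let $\Theta\subset\mathbb R^d$ be nonempty, $\delta\ge6$, $T\ge10\delta$, $0<\alpha\le1/4$ and $u=\log\{T/(\alpha\delta)\}$.*

*(i) If $\kappa>C\,\mathcal R(\Theta,u)$, there is a library for which the procedure of Section 2.1 satisfies*
$$P\Big(\hat N=N,\ \max_j|\hat r_j-r_j|\le\delta/2\Big)\ge1-\alpha\qquad\text{for all }f\in\mathcal F(\Theta,\delta,\kappa).$$

*(ii) If $0<\kappa<c\,\mathcal R(\Theta,u)/\sqrt\ell$ and $0\notin\Theta$, no estimator $\tilde N$ satisfies $P(\tilde N=N)\ge1-\alpha$ for all $f\in\mathcal F(\Theta,\delta,\kappa)$.*

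The gap between the two conditions does not depend on $T$, $\delta$, $N$, $\alpha$ or $\Theta$.

#### 2.2.3 The inequality behind the lower bounds

Call the law of a random vector $\theta\in\mathbb R^d$ *$u$-spread* if
$$P\{\theta^\top A\theta\ge\lambda(A,v)\}\le e^{u-v}\qquad\text{for all nonzero }A\succeq0\text{ and all }v\ge u.\tag{2.3}$$
A greedy argument shows that a set with no good cover carries a spread law. The main work is to show that a spread law cannot be detected.

**Theorem 2.3.** *Let $u\ge\ell$, and let $\theta$ have a finitely supported $u$-spread law. There is a set $G$ with $P(\theta\in G)\ge1/2$ such that*
$$E\big[\exp\{c\langle\theta,\theta'\rangle/\ell\}\ \big|\ \theta,\theta'\in G\big]\le e^{u/\ell}.$$

The hypothesis concerns only quadratic forms, while the conclusion controls the moment tensors of every order.

## 3 Practicalities and variants

### 3.1 Choice of the library

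If $\Theta$ is the unit sphere, the library $\{I_d\}$ gives $\mathcal R^2\le\sqrt{du}+u$. If $\Theta=\{\theta:\max_j|\theta_j|\ge1\}$, the coordinate projections give $\mathcal R^2\le2(u+\log d)$. With $\alpha=1/T$, the latter recovers the order of the signal conditions of Anastasiou and Papanastasiou (2022). If $\Theta$ consists of the unit vectors in a union of $M$ subspaces of dimension $k$, the projections onto them give $\mathcal R^2\le\sqrt{k(u+\log M)}+u+\log M$.

The user need not commit to one class. Interleaving $K$ libraries multiplies each index by at most $K$. One procedure therefore serves $K$ classes at the cost of replacing $u$ by $u+\log K$.

### 3.2 The logarithmic factor

**Proposition 3.1.** *Fix $\alpha\le1/4$. Let $\Theta$ be the set of vectors in $\{-1,0,1\}^d$ with at least $s=\lfloor\sqrt d/\ell\rfloor$ nonzero entries. For large $d$ and all $u\ge1$,*
$$\kappa^*(\Theta,\alpha)\le\sqrt{6\log\ell},\qquad\mathcal R(\Theta,u)\ge c\sqrt\ell.$$

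*Proof.* Let $x=\sqrt{6\log\ell}$ and $p=P(|g_1|>x)\le2\ell^{-3}$. Count the coordinates with $|Y_j|>x$. Under the null, the count has mean $dp$ and variance at most $dp=o(s^2)$. If $\mu$ has $s'\ge s$ nonzero entries, each of size at least $x$, the count has mean at least $dp+s'(1/2-p)$ and variance at most $dp+s'$. By Chebyshev's inequality, rejecting above $dp+s/4$ has vanishing errors.

For the second claim, take independent $\theta_j$ equal to $1$ or $-1$ with probability $s/d$ each, and to $0$ otherwise. Then $P(\theta\in\Theta)\to1$, the squared subgaussian norm of $\theta_j$ is at most $C/\ell$, and $E\theta^\top A\theta\le2\|A\|_F/\ell$. For any library, the Hanson–Wright inequality (Rudelson and Vershynin, 2013) gives
$$P\{\theta^\top A_i\theta>(C/\ell)\lambda(A_i,u+\log i)\}\le(i+1)^{-2}.$$
These probabilities sum to less than $2/3$. Hence some $\theta\in\Theta$ violates (2.2) for every $i$ when $\kappa^2<\ell/C$. ∎

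So $\sqrt\ell$ in Theorem 2.1 cannot be replaced by anything of smaller order than $\sqrt{\log d/\log\log d}$.

## 4 Conclusion

A maximum of weighted $L_2$ statistics is a nearly optimal aggregator for every class of changes in the mean or slope, and the exponent $1/2$ of the logarithmic loss is optimal. A factor $\sqrt{\log\log d}$ remains between Theorem 2.1 and Proposition 3.1, and we do not know which order is correct.

The results have three further limits. The library depends on the class and may be exponentially large, so we make no claim about computation. The locations are recovered only to within half the spacing. Finally, the noise is Gaussian with known covariance.

## Appendix A. Auxiliary results

Let $\gamma$ be the standard Gaussian measure. Let $\mathcal K$ be the class of convex functions on $\mathbb R^d$ with 1-Lipschitz gradient, so that $0\preceq\nabla^2\varphi\preceq I$ almost everywhere. Besides Gaussian concentration and the Gaussian Poincaré inequality, we use the following known results.

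**(F1)** (van Handel, 2025, Corollary 1.2.) Suppose that $U$ is centred and $P(|\langle e,U\rangle|>x)\le2e^{-x^2/2}$ for all unit $e$ and $x\ge0$. Then $U$ can be coupled with $g$ so that $U=C_0E[g\mid U]$, where $C_0\ge1$ is universal.

**(F2)** (Talagrand, 1996.) If $U$ has density at most $e^a$ with respect to $\gamma$, it can be coupled with $g$ so that $E|U-g|^2\le2a$.

**(F3)** (Caffarelli, 2000.) A probability measure with a smooth, positive, log-concave density with respect to $\gamma$ is the law of $\nabla\phi(g)$ for some $\phi\in\mathcal K$. Equivalently, it is the law of $g-\nabla\varphi(g)$, where $\varphi=|\cdot|^2/2-\phi\in\mathcal K$.

**(F4)** (Tropp, 2012, Lemmas 3.4 and 4.3.) For symmetric $n\times n$ matrices $H_i$, we have $E\operatorname{tr}\exp(\sum_ig_iH_i-\frac12\sum_iH_i^2)\le n$.

**(F5)** (Laurent and Massart, 2000.) For nonzero $A\succeq0$, the events $g^\top Ag-\operatorname{tr}A\ge2\lambda(A,v)$ and $\operatorname{tr}A-g^\top Ag\ge2\lambda(A,v)$ each have probability at most $e^{-v}$.

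We also need two elementary facts. Write $\mathcal Z_U(t)=Ee^{t\langle U,U'\rangle}$. Expanding $e^{\langle x,y\rangle}=\sum_k\langle x^{\otimes k},y^{\otimes k}\rangle/k!$ shows that $\mathcal Z_U$ is nondecreasing on $[0,\infty)$. By Cauchy–Schwarz, it also shows that for $a\ge0$ and $(a,U)$ independent of $V$,
$$\big(E\,a\,e^{\sqrt{st}\langle U,V\rangle}\big)^2\le E\big[aa'e^{s\langle U,U'\rangle}\big]\,\mathcal Z_V(t).\tag{A.1}$$
Next, factor $S_b\otimes S_b^\top$ into $S_b\otimes I$ and $I\otimes S_b^\top$ in either order, and view the sum over $b$ as a block row times a block column. This gives
$$\Big\|\sum_bS_b\otimes S_b^\top\Big\|\le\min\Big\{\Big\|\sum_bS_bS_b^\top\Big\|,\ \Big\|\sum_bS_b^\top S_b\Big\|\Big\}.\tag{A.2}$$

The first lemma is a matrix Khintchine inequality of the type introduced by Bandeira et al. (2023). We prove it by the operator method of Bandeira et al. (2026) and claim no novelty for it.

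**Lemma A.1.** *Let $Z=\sum_cg_cZ_c$, where the $Z_c$ have at most $d^2$ rows and columns. Put $\tau^2=\max\{\|\sum_cZ_cZ_c^\top\|,\|\sum_cZ_c^\top Z_c\|\}$, $\nu^2=\|(\langle Z_c,Z_e\rangle)_{c,e}\|$ and $p=\lceil\ell\rceil$. Then*
$$(E\|Z\|^{2p})^{1/2p}\le C\{\tau+\sqrt\ell\min(\tau,\nu)\}.$$

*Proof.* On $L_2(\gamma)$, multiplication by $g_c$ equals $\partial_c+\partial_c^*$, and $\partial_c\partial_e^*=1_{c=e}+\partial_e^*\partial_c$. For a vector-valued polynomial $\phi$ of degree at most $p$,
$$E\Big|\sum_cZ_c^\top\partial_c^*\phi\Big|^2=E\Big\langle\phi,\sum_cZ_cZ_c^\top\phi\Big\rangle+\sum_{c,e}E\langle\partial_e\phi,Z_cZ_e^\top\partial_c\phi\rangle.$$
Up to reordering of rows and columns, the block matrix in the last sum is $\sum_bS_b\otimes S_b^\top$ with $(S_b)_{ac}=(Z_c)_{ab}$. By (A.2), its norm is at most $\min(\tau,\nu)^2$. Also $\sum_cE|\partial_c\phi|^2\le pE|\phi|^2$.

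On these polynomials, $\sum_cZ_c^\top\partial_c^*$ therefore has norm at most $K=\{\tau^2+p\min(\tau,\nu)^2\}^{1/2}$. The same holds for $\sum_cZ_c\partial_c^*$, and hence for the adjoints of both, which lower the degree. So multiplication by $Z$ or $Z^\top$ has norm at most $2K$ there. Applying $p$ alternating factors to each constant basis vector gives $E\operatorname{tr}(ZZ^\top)^p\le d^2(2K)^{2p}$. ∎

The second lemma is a noise sensitivity bound in the spirit of Benjamini et al. (1999). The mean Hessian plays the role of the influences, as in De et al. (2021).

**Lemma A.2.** *Let $\varphi\in\mathcal K$, $0\le t\le1/2$, and let $z\sim\gamma$ be independent of $g$. Then*
$$E_z\big\|E_g\nabla^2\varphi(\sqrt t\,z+\sqrt{1-t}\,g)\big\|_F^2\le e^{C\ell t}\big(1+\|E\nabla^2\varphi(g)\|_F^2\big).$$

*Proof.* Put $H=\nabla^2\varphi(g)$, $F_2=EH$, $F_3=E[g\otimes H]$ and $F_4=E[(gg^\top-I)\otimes H]$. Integration by parts identifies these tensors as Hermite coefficients of $\varphi$, so each is symmetric in all its indices.

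**Step 1: a bound involving $F_4$.** Let $R=(R_{ac,a'c'})$ be a positive semidefinite matrix on $\mathbb R^d\otimes\mathbb R^d$ with $(P\otimes I)R=R$, where $P$ is an orthogonal projection. Let $\operatorname{tr}_1$ and $\operatorname{tr}_2$ denote the partial traces over the first and second factors. We claim that
$$E\langle R,gg^\top\otimes H\rangle\le\langle\operatorname{tr}_1R,F_2\rangle+C\,b(R)\,(1+\langle P,F_2\rangle),\tag{A.3}$$
where $b(R)=\sqrt{\ell\|\operatorname{tr}_2(R^2)\|}+\ell\|R\|+\ell\|\operatorname{tr}_1R\|$.

Write $g=(x+y)/\sqrt2$ with $x,y$ independent standard Gaussians, so that $E[xy^\top\mid g]=(gg^\top-I)/2$. The symmetry of $F_4$ lets us exchange $(a,a')$ with $(c,c')$. Hence the left side of (A.3) equals
$$\langle\operatorname{tr}_1R,F_2\rangle+2E\langle\mathcal X,H\rangle,\qquad\mathcal X_{aa'}=\sum_{c,c'}R_{ac,a'c'}x_cy_{c'}.$$

Apply Lemma A.1 in $y$, given $x$. This bounds $\mathcal X$ by $C\sqrt\ell$ times the larger norm of two matrices. Both have entries $\sum_cR_{ac,a'c'}x_c$, with the indices split into rows and columns as $a|a'c'$ and $ac'|a'$. Now apply Lemma A.1 in $x$ to these two matrices. Their parameters are norms of rearrangements of $R$:

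- The splits $a|ca'c'$ and $acc'|a'$ have norm $\|\operatorname{tr}_2(R^2)\|^{1/2}$.
- The split $ac|a'c'$ has norm $\|R\|$.
- The split $ac'|ca'$ has norm at most $\|\operatorname{tr}_1R\|$. To see this, write $R_{ac,a'c'}=\sum_b(S_b)_{ac}(S_b)_{a'c'}$ and use (A.2).
- The split $c|aa'c'$ has norm $\|\operatorname{tr}_1(R^2)\|^{1/2}\le\|R\|+\|\operatorname{tr}_1R\|$.

The first three items bound $\tau$ and the last gives $\nu$. Thus $(E\|\mathcal X\|^{2p})^{1/2p}\le Cb(R)$. Since $|\langle\mathcal X,H\rangle|\le\|\mathcal X\|\langle P,H\rangle$, $0\le\langle P,H\rangle\le d$ and $d^{1/2p}\le C$, Hölder's inequality gives (A.3).

**Step 2: a bound for $F_3$.** We show that
$$\|F_3\|_F^2\le C\ell\,(1+\|F_2\|_F^2).\tag{A.4}$$
Assume $F_3\ne0$. Put $\mathcal T=F_3/\|F_3\|_F$ and $\sigma_{aa'}=\sum_{b,c}\mathcal T_{abc}\mathcal T_{a'bc}$, so that $\operatorname{tr}\sigma=1$. Let $J=\lceil\log_4d\rceil+1\le C\ell$ and $w_j=2^{-j}$ for $0\le j<J$. Let $P_j$ be the spectral projection of $\sigma$ on $(w_j^2/4,w_j^2]$, with the last interval replaced by $[0,w_{J-1}^2]$. Write $P_{\ge j}=\sum_{k\ge j}P_k$ and $W=\sum_jw_jP_j$. Then $\sigma\preceq W^2$ and $\|W\|_F^2\le5$.

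For $i\le j$, let $S_{ij}=(P_i\otimes P_j\otimes P_{\ge j})\mathcal T$, viewed as a matrix with row index $b$ and column index $(a,c)$. Let $S_i=\sum_{j\ge i}S_{ij}$. Because $\mathcal T$ is symmetric and the $S_{ij}$ are disjoint blocks of it, we have $\frac16\le\sum_i\|S_i\|_F^2\le1$ and
$$\|S_{ij}\|\le w_j,\qquad\operatorname{tr}_2(S_i^\top S_i)\preceq w_i^2I,\qquad\sum_{i\le j}\operatorname{tr}_1(S_{ij}^\top S_{ij})\preceq P_{\ge j}W^2.\tag{A.5}$$
With $q_k=2^{-k/2}+1/J$, define
$$U_i=\sum_{j\ge i}q_{j-i}w_jP_j,\qquad M_i=(U_i^2+S_iS_i^\top/J)^{1/2},\qquad R_i=S_i^\top M_i^{-1}S_i,$$
where the inverse is taken on the range of $P_{\ge i}$.

The square root is operator monotone, so $M_i\succeq U_i$. It follows that $\|M_i-U_i\|_F^2\le\operatorname{tr}(M_i^2-U_i^2)=\|S_i\|_F^2/J$, and therefore $\sum_i\|M_i-U_i\|_F\le1$. Since $\sum_iU_i\preceq5W$, we get $\|\sum_iM_i\|_F\le C$.

From $S_iS_i^\top\preceq JM_i^2$ and $M_i\succeq U_i$ we obtain
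$$R_i^2\preceq JS_i^\top S_i,\qquad R_i\preceq\sum_{j\ge i}\frac{S_{ij}^\top S_{ij}}{q_{j-i}w_j}.$$
By (A.5) and $q_k\ge2^{-k/2}$, these give $\|\operatorname{tr}_2(R_i^2)\|\le Jw_i^2$ and $\|R_i\|,\|\operatorname{tr}_1R_i\|\le4w_i$. Hence $b(R_i)\le C\ell w_i$. By (A.5) and $q_k\ge1/J$, they also give
$$\sum_i\operatorname{tr}_1R_i\preceq J\sum_jw_j^{-1}P_{\ge j}W^2\preceq2JW.$$

Because $H\succeq0$, the Cauchy–Schwarz inequality yields
$$\|F_3\|_F\|S_i\|_F^2=E\langle S_i(g\otimes I),H\rangle\le\langle M_i,F_2\rangle^{1/2}\big(E\langle R_i,gg^\top\otimes H\rangle\big)^{1/2}.$$
Sum over $i$, use Cauchy–Schwarz again, and apply (A.3) with $P=P_i$. The result is
$$\tfrac1{36}\|F_3\|_F^2\le C\|F_2\|_F\cdot\ell\,(1+\langle W,F_2\rangle),$$
which implies (A.4).

**Step 3: the heat flow.** Let $\Gamma_t(x)=E\nabla^2\varphi(x+\sqrt{1-t}\,g)$ and $\Phi(t)=E\|\Gamma_t(\sqrt t\,z)\|_F^2$. Along a Brownian motion, $\Gamma_t$ is a martingale, so $\Phi'(t)=E\|\nabla\Gamma_t(\sqrt t\,z)\|_F^2$. Applying (A.4) to $\varphi(x+\sqrt{1-t}\,\cdot)/(1-t)\in\mathcal K$ gives
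$$(1-t)\|\nabla\Gamma_t(x)\|_F^2\le C\ell\,(1+\|\Gamma_t(x)\|_F^2).$$
Thus $\Phi'\le C\ell(1+\Phi)$ on $[0,1/2]$, and Grönwall's inequality completes the proof. ∎

The third lemma combines a matrix level-one inequality (compare Ben-Aroya et al., 2008) with a smooth form of the pinching argument from quantum information theory. Let $\mathcal H$ be the Hilbert space of symmetric $d\times d$ matrix-valued functions on $\mathbb R^d$, with inner product $\int\langle D(z),D'(z)\rangle\,\gamma(dz)$.

**Lemma A.3.** *Let $D$ be a random element of $\mathcal H$ with $0\preceq D(z)\preceq I$. Let $u\ge\ell$ and $K\ge1$. Suppose that every event $B$ of positive probability determined by $D$ satisfies*
$$\|E[D\mid B]\|_{\mathcal H}\le K\sqrt{u+\log(1/P(B))}.$$
*Then $E\exp\{c\langle D,D'\rangle_{\mathcal H}/(K\ell)^2\}\le2^{u/\ell}$.*

*Proof.* Let $0\preceq\Xi\preceq I$ be an $n\times n$ random matrix defined jointly with $D$, and let $\rho=E\Xi$. We first prove that
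$$V:=E\big[\langle\Xi,\Xi'\rangle\langle D,D'\rangle_{\mathcal H}\big]\le1+CK^2\ell\,(u+\log n)\,\|\rho\|_F^2.\tag{A.6}$$
Since $V\le d\|\rho\|_F^2$, we may assume $\|\rho\|_F^2\ge1/d$. Restrict to the range of $\rho$ and diagonalise it, with eigenvalues $\rho_a>0$. Let $D_i$ be the coordinates of $D$ in an orthonormal basis of $\mathcal H$, and put
$$Q_i=E[D_i\Xi],\qquad V_{ab}=\sum_i(Q_i)_{ab}^2,\qquad x_{ab}=\log(\rho_a/\rho_b).$$
Then $V=\sum_{a,b}V_{ab}$.

**Step 1: a weighted bound.** For unit $e\in\mathcal H$, the hypothesis gives $P(\langle e,D\rangle>Kx)\le e^{u-x^2}$. Let $\varepsilon$ be independent of $D$, equal to $1$ or $-1$ with probability $e^{-u}/2$ each, and to $0$ otherwise. Then (F1) applies to any finite set of coordinates of $\varepsilon D/K$. For finitely many symmetric matrices $H_i$, put
$$\Lambda=\sum_iD_iH_i/(C_0K)-\tfrac12\sum_iH_i^2.$$
Convexity of the trace exponential and (F4) give $E\operatorname{tr}e^\Lambda\le2ne^u$.

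The weight $\omega=\operatorname{tr}(\rho\Xi)/\|\rho\|_F^2$ has mean one and lies in $[0,\sqrt{nd}\,]$. By Jensen's inequality,
$$E\operatorname{tr}(\rho^{1/2}\Xi\rho^{1/2}\Lambda)\le\|\rho\|_F^2\,E[\omega\lambda_{\max}(\Lambda)]\le\|\rho\|_F^2\log(2ne^u\sqrt{nd}).$$
The left side equals
$$\sum_{i,a,b}\Big\{\frac{\sqrt{\rho_a\rho_b}}{C_0K}(Q_i)_{ab}(H_i)_{ab}-\frac{\rho_a^2+\rho_b^2}4(H_i)_{ab}^2\Big\}.$$
Maximising over the entries, and then letting the number of matrices grow, we obtain
$$\sum_{a,b}\frac{V_{ab}}{\cosh x_{ab}}\le CK^2(u+\log n)\|\rho\|_F^2.\tag{A.7}$$

**Step 2: removing the weight.** A Schur complement gives $Q_i\rho^{-1}Q_i\preceq E[D_i^2\Xi]$. Since $\sum_iD_i^2\le d$,
$$\sum_{a,b}V_{ab}\cosh x_{ab}=\sum_i\operatorname{tr}(\rho Q_i\rho^{-1}Q_i)\le d\|\rho\|_F^2.$$
The pairs with $|x_{ab}|>\Omega:=\log(2d)$ therefore contribute at most $\|\rho\|_F^2$ to $V$. Now consider
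$$\psi(t)=\sum_{a,b}V_{ab}\cos(tx_{ab})=E\big[\operatorname{tr}(\Xi\rho^{\mathrm it}\Xi'\rho^{-\mathrm it})\,\langle D,D'\rangle_{\mathcal H}\big].$$
Both factors inside the expectation are inner products of positive semidefinite objects, so $\psi\ge0$ on $\mathbb R$. For $|t|\le1/\Omega$ we have $\psi(t)\ge(V-3\|\rho\|_F^2)/2$, because $\cos1>1/2$. The identity
$$\frac1{\cosh x}=\int_{\mathbb R}\frac{\cos(tx)}{2\cosh(\pi t/2)}\,dt$$
now gives $V\le3\|\rho\|_F^2+C\Omega\sum_{a,b}V_{ab}/\cosh x_{ab}$. Together with (A.7), this proves (A.6).

**Step 3: iteration.** Apply (A.6) to $\Xi=D(z_1)\otimes\dots\otimes D(z_k)$, with $n=d^k$, and average over independent $z_1,\dots,z_k\sim\gamma$. For $a_k=\max(1,E\langle D,D'\rangle_{\mathcal H}^k)$, this gives
$$a_{k+1}\le CK^2\ell^2(u/\ell+k)\,a_k.$$
Hence $\sum_ks^ka_k/k!\le(1-CK^2\ell^2s)^{-u/\ell}$. Take $s=1/(2CK^2\ell^2)$. ∎

## Appendix B. Proof of Theorem 2.3

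We first hide $\theta$ inside an exactly Gaussian vector, using noise that is a contraction of a Gaussian. We then bound the overlap of $\theta$ by the overlap of the Hessians that describe the contraction. Put $\vartheta=\theta/C_0$.

**Step 1: the coupling.** This step adapts the maximum entropy coupling of Hua et al. (2026). Let $\varepsilon$ be as in the proof of Lemma A.3. By (2.3) with $A=ee^\top$, (F1) applies to $\varepsilon\theta$. Take the resulting Gaussian vector to be conditionally independent of $(\varepsilon,\theta)$ given $\varepsilon\theta$. Given $\varepsilon=1$, its conditional mean given $\theta$ is $\vartheta$, and its density with respect to $\gamma$ is at most $2e^u\le e^{2u}$. By (F2), $\theta$ can thus be coupled with some $g_0\sim\gamma$ so that
$$E\big|\vartheta-E[g_0\mid\theta]\big|^2\le4u.\tag{B.1}$$

Suppose that $\theta$ has $n$ atoms, with masses $\pi_\theta$, and let $\zeta=1/\log(2n)$. Attach to each atom a vector $v_\theta$ and a number $c_\theta$. Put $\psi(y)=\log\sum_\theta e^{\langle v_\theta,y\rangle+c_\theta}$ and $\bar v^2=E|v_\theta|^2$, and consider
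$$\Psi=E\psi(g_0)-E[\langle v_\theta,\vartheta\rangle+c_\theta]+\zeta\bar v^2/2.$$
Since $\psi(g_0)\ge\langle v_\theta,g_0\rangle+c_\theta$, (B.1) gives $\Psi\ge\zeta\bar v^2/2-2\sqrt u\,\bar v$. Adding a constant to all the $c_\theta$ leaves $\Psi$ unchanged, so we may impose $Ec_\theta=0$. As $E\psi(g_0)\ge\max_\theta c_\theta$, the sublevel sets are then compact, and a minimiser exists. Comparison with the value $\log n$ at the origin gives $\zeta\bar v\le5\sqrt u$.

At the minimiser, the functions $p_\theta(y)=e^{\langle v_\theta,y\rangle+c_\theta-\psi(y)}$ are log-concave and sum to one. The first-order conditions read
$$Ep_\theta(g)=\pi_\theta,\qquad E[g\,p_\theta(g)]=\pi_\theta(\vartheta-\zeta v_\theta).$$
Given $\theta$, draw $Y$ with density $p_\theta/\pi_\theta$ with respect to $\gamma$. Then $Y\sim\gamma$, and $\xi=E[Y\mid\theta]$ satisfies $E|\xi-\vartheta|^2\le25u$. Let $G$ be the set of atoms with $|\xi-\vartheta|^2\le50u$, so that $P(\theta\in G)\ge1/2$.

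By (F3), we may write
$$Y=\xi+g-\nabla\varphi_\theta(g),\qquad\varphi_\theta\in\mathcal K,\qquad E_g\nabla\varphi_\theta(g)=0,$$
with $g$ independent of $\theta$. Put $F_\theta=E_g\nabla^2\varphi_\theta(g)$. The Poincaré inequality gives $E_g[\nabla\varphi_\theta\nabla\varphi_\theta^\top]\preceq E_g(\nabla^2\varphi_\theta)^2\preceq F_\theta$. So
$$\operatorname{Cov}(Y\mid\theta)=I-2F_\theta+E_g[\nabla\varphi_\theta\nabla\varphi_\theta^\top]\preceq I-F_\theta,$$
or equivalently
$$F_\theta\preceq\xi\xi^\top+E[I-YY^\top\mid\theta].\tag{B.2}$$

**Step 2: reduction to the Hessians.** In this step and the next, all copies of $\theta$ are conditioned to lie in $G$. Fix $0<\beta\le1/(50\ell)$ and put $\eta^2=8\beta$.

For a fixed vector $v$, a Gaussian change of variables and Jensen's inequality give
$$E\big[e^{\langle v,Y\rangle-|v|^2/2}\mid\theta\big]=e^{\langle v,\xi\rangle}E_ge^{-\langle v,\nabla\varphi_\theta(g+v)\rangle}\ge e^{\langle v,\xi\rangle-Q_\theta(v)},$$
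where $Q_\theta(v)=\int_0^1v^\top E_g\nabla^2\varphi_\theta(g+sv)\,v\,ds$. Before conditioning on $G$, the left side has mean one. Hence $Ee^{\langle v,\xi\rangle-Q_\theta(v)}\le2$, and Cauchy–Schwarz gives $(Ee^{\langle v,\xi\rangle/2})^2\le2Ee^{Q_\theta(v)}$.

Take $v=2\beta\xi'$. Define $H_\theta(y)=E_g\nabla^2\varphi_\theta(\eta y+\sqrt{1-\eta^2}\,g)$ and $\tau_s=2s\beta/\eta$, so that $\tau_s^2\le\beta/2$. For an independent $y\sim\gamma$, we have $E_g\nabla^2\varphi_\theta(g+sv)=E_yH_\theta(y+\tau_s\xi')$. Jensen's inequality and another change of variables give
$$\mathcal Z_\xi(\beta)^2\le2\int_0^1E\Big[e^{\tau_s\langle\xi',y\rangle-\tau_s^2|\xi'|^2/2}\,\exp\{4\beta^2\xi'^\top H_\theta(y)\xi'\}\Big]ds.$$

The last exponential equals $E_we^{\sqrt8\beta\langle\xi',w\rangle}$ with $w\sim N(0,H_\theta(y))$. Given $y$, apply (A.1) with parameters $\beta/2$ and $16\beta$, and then apply Cauchy–Schwarz in $y$. The integrand is at most
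$$\mathcal Z_\xi(\tau_s^2+\beta/2)^{1/2}\,\big(Ee^{16\beta\langle w,w'\rangle}\big)^{1/2},$$
where $w$ and $w'$ are independent given the common $y$. The first factor is at most $\mathcal Z_\xi(\beta)^{1/2}$. For independent centred Gaussians with covariances $H,H'\preceq I$, since $256\beta^2\le1/2$,
$$Ee^{16\beta\langle w,w'\rangle}=\det(I-256\beta^2HH')^{-1/2}\le e^{256\beta^2\langle H,H'\rangle}.$$
Therefore
$$\mathcal Z_\xi(\beta)^3\le4\,E\exp\{256\beta^2\langle H_\theta(y),H_{\theta'}(y)\rangle\}.\tag{B.3}$$

**Step 3: decoupling.** The two matrices in (B.3) share the vector $y$. To separate them, take independent $y_1,y_2\sim\gamma$ and define
$$D(z)=E_g\nabla^2\varphi_\theta\big(\sqrt2\,\eta y_1+\eta z+\sqrt{1-3\eta^2}\,g\big).$$
Define $D'$ in the same way from $(\theta',y_2)$, so that it is an independent copy of $D$. Put $y=(y_1+y_2)/\sqrt2$ and $y_-=(y_1-y_2)/\sqrt2$. Then
$$\sqrt2\,y_1+z=y+(z+y_-),\qquad\sqrt2\,y_2+z=y+(z-y_-).$$
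For an independent $z\sim\gamma$, the vectors $z+y_-$ and $z-y_-$ are $N(0,2I)$, independent of each other and of $y$. It follows that
$$E[\langle D,D'\rangle_{\mathcal H}\mid\theta,\theta',y]=\langle H_\theta(y),H_{\theta'}(y)\rangle.$$
By (B.3) and Jensen's inequality,
$$\mathcal Z_\xi(\beta)^3\le4\,E\exp\{256\beta^2\langle D,D'\rangle_{\mathcal H}\}.\tag{B.4}$$

**Step 4: the hypothesis of Lemma A.3.** Return to the unconditioned law, with $y_1$ independent of $(\theta,Y)$. Let $B\subset\{\theta\in G\}$ be an event of positive probability determined by $(\theta,y_1)$, and put $t=u+\log(1/P(B))$.

For nonzero $A\succeq0$, (2.3) gives $P\{\theta^\top A\theta\ge\lambda(A,t+s)\mid B\}\le e^{-s}$ for $s\ge0$. Since $\lambda(A,t+s)\le(1+s)\lambda(A,t)$, we get $E[\theta^\top A\theta\mid B]\le2\lambda(A,t)$. In the same way, (F5) gives $E[\operatorname{tr}A-Y^\top AY\mid B]\le4\lambda(A,t)$. On $G$ we also have $\xi^\top A\xi\le2\theta^\top A\theta+100u\|A\|$. So (B.2) yields
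$$\langle A,E[F_\theta\mid B]\rangle\le C\lambda(A,t).\tag{B.5}$$

Let $A\succeq0$ have $\|A\|_F\le1$, and split its spectrum at $t^{-1/2}$. By (B.5), the lower part contributes at most $C\sqrt t$ to $\langle A,E[F_\theta\mid B]\rangle$. The upper part has trace at most $\sqrt t$, and $F_\theta\preceq I$. Hence $\|E[F_\theta\mid B]\|_F\le C\sqrt t$.

Next, put $b^2=1-2\eta^2\ge1/2$ and $\bar D=E_zD(z)=E_g\nabla^2\varphi_\theta(\sqrt2\,\eta y_1+bg)$. Its mean given $\theta$ is $F_\theta$. For symmetric $A$ with $\|A\|_F\le1$, the derivative of $\langle A,\bar D\rangle$ with respect to $y_1$ in a unit direction $e$ is
$$\sqrt2\,\eta\,b^{-2}E_g\big[(g^\top Ag-\operatorname{tr}A)\,\partial_e\varphi_\theta(\sqrt2\,\eta y_1+bg)\big].$$
This is bounded by $C$, by Cauchy–Schwarz and the Poincaré inequality. Gaussian concentration then gives $E[\langle A,\bar D-F_\theta\rangle\mid B]\le C\sqrt t$. So $\|E[\bar D\mid B]\|_F\le C\sqrt t$.

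Finally, the function $x\mapsto b^{-2}E[\varphi_\theta(\sqrt2\,\eta y_1+bx)\mid B]$ belongs to $\mathcal K$ and has mean Hessian $E[\bar D\mid B]$. Applying Lemma A.2 to it at time $\eta^2/b^2\le1/(2\ell)$ gives
$$\|E[D\mid B]\|_{\mathcal H}\le C\sqrt t.$$
Conditioning on $G$ changes $\log P(B)$ by at most $\log2$. Thus, under the conditioned law, $D$ satisfies the hypothesis of Lemma A.3 with a universal $K$ that does not depend on $\beta$.

**Step 5: conclusion.** Take $\beta=c/\ell$ with $c$ small enough. By (B.4) and Lemma A.3, $\mathcal Z_\xi(\beta)^3\le4\cdot2^{u/\ell}$, so $\mathcal Z_\xi(\beta)\le e^{u/\ell}$. The remainder $\chi=\vartheta-\xi$ has $|\chi|^2\le50u$ on $G$, so $\mathcal Z_\chi(\beta)\le e^{u/\ell}$ as well. Expand $\langle\vartheta,\vartheta'\rangle$ into four terms. Convexity of the exponential and (A.1) give
$$\mathcal Z_\vartheta(\beta/4)\le\tfrac14\big\{\mathcal Z_\xi(\beta)^{1/2}+\mathcal Z_\chi(\beta)^{1/2}\big\}^2\le e^{u/\ell}.\qquad∎$$

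## Appendix C. Proof of Theorem 2.1

**Step 1: the upper bound.** By (F5), $P\{L_u(g)>2\}\le e^{-u}\sum_i(i+1)^{-2}\le e^{-u}$. We claim that
$$\mu^\top A_i\mu\ge48\lambda(A_i,u+\log i)\ \text{ for some }i\quad\Longrightarrow\quad P\{L_u(\mu+g)\le2\}\le e^{-u}/2.\tag{C.1}$$
Put $q=\mu^\top A_i\mu$, $v=u+2\log(i+1)$ and $\lambda=\lambda(A_i,v)$. As $v\le3(u+\log i)$, we have $q\ge16\lambda$. The variable $2\mu^\top A_ig$ is centred Gaussian with variance at most $4\|A_i\|q$. So, with probability at least $1-2e^{-v}$,
$$(\mu+g)^\top A_i(\mu+g)-\operatorname{tr}A_i\ge q-2\sqrt{2\lambda q}-2\lambda>2\lambda.$$
This proves (C.1). With (2.2), it gives $\kappa^*\le7\mathcal R(\Theta,u)$.

**Step 2: a set with no good cover carries a spread law.** Let $\bar u\ge\ell$, and suppose that $\Theta$ carries no finitely supported $\bar u$-spread law. We show that $\mathcal R(\Theta,\bar u)\le C$.

Place $I_d$ first in the library. It covers every $\theta$ with $|\theta|^2\ge\sqrt{d\bar u}+\bar u$. The remaining points of $\Theta$ contain a $(\sqrt{\bar u}/2)$-net of themselves with at most $(Cd)^d$ elements.

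The uniform law on the net is not spread. Hence there are $A_1$ and $v_1\ge\bar u$ such that a fraction greater than $e^{\bar u-v_1}$ of the net satisfies $\theta^\top A_1\theta\ge\lambda(A_1,v_1)$. Remove those points, and repeat with the uniform law on what remains, until the net is exhausted. The fractions removed sum to at most the harmonic number of the size of the net. Therefore $\sum_ie^{\bar u-v_i}\le Cd^2$.

Reorder so that the $v_i$ increase. Then $ie^{\bar u-v_i}\le Cd^2$, and since $v_i\ge\ell$, we have $\bar u+\log(i+1)\le Cv_i$. If $\theta$ is within $\sqrt{\bar u}/2$ of a net point removed by $A_i$, then
$$|A_i^{1/2}\theta|\ge\sqrt{\lambda(A_i,v_i)}-\tfrac12\sqrt{\|A_i\|\bar u}\ge\tfrac12\sqrt{\lambda(A_i,v_i)}.$$
So $I_d,A_1,A_2,\dots$ covers $\Theta$ at amplitude $C$ and level $\bar u$.

**Step 3: the lower bound.** Let $u\ge1$ and $0<a<\mathcal R(\Theta,u\ell)/C$. By Step 2, $a\Theta$ carries a $u\ell$-spread law. Theorem 2.3 then gives a law on $\Theta$ with $\mathcal Z_\theta(ca^2/\ell)\le e^u$. By Jensen's inequality, $\mathcal Z_\theta(s/10)\le\mathcal Z_\theta(s)^{1/10}$. We have shown that
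$$0<\kappa<c\,\mathcal R(\Theta,u\ell)/\sqrt\ell\quad\Longrightarrow\quad\mathcal Z_\theta(\kappa^2)\le e^{u/10}\ \text{ for some finitely supported law on }\Theta.\tag{C.2}$$
Under the null, the likelihood ratio of $\kappa\theta+g$ against $g$ has second moment $\mathcal Z_\theta(\kappa^2)$. By Cauchy–Schwarz, a test of level $\alpha=e^{-u}\le1/4$ has average power at most $(\alpha e^{u/10})^{1/2}=\alpha^{0.45}<3/4$. Hence $\kappa^*\ge\kappa$. The first inequality of the theorem is the monotonicity of $\mathcal R$ in $u$. ∎

## Appendix D. Proof of Theorem 2.2

**Step 1: the contrasts.** Every $Y_I$ has covariance $I_d$. For the window with indices $(h,k)$, the numerator of $Y_I$ has mean $\sum_rb(r-kh)\Delta_r$, where
$$b(x)=\#\big\{(t,i_0,\dots,i_m):\ 1\le t\le h,\ 0\le i_0,\dots,i_m<h,\ t+i_0+\dots+i_m+m=x\big\}.$$
The weight $b(r-kh)$ vanishes unless $r\in I$. Hence $Y_I\sim N(0,I_d)$ if $I$ contains no change-point. Also $\sum_{k\in\mathbb Z}b(r-kh)=h^{m+1}$, with at most three nonzero terms.

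Take the dyadic $h\in(\delta/12,\delta/6]$. The windows of this scale that contain $r_j$ have length at most $\delta/2$, lie in $(0,T]$, and contain no other change-point. One of them, say $I_j$, has $b\ge h^{m+1}/3$. By (A), $EY_{I_j}=a_j\theta_j$ with $|a_j|\ge c\kappa$.

**Step 2: proof of (i).** Choose a library that covers $\Theta$ at amplitude $\kappa/C$ and level $u$. There are at most $T/h$ windows at each scale $h$. So the probability of flagging some window without a change-point is at most $\sum_h(T/h)e^{-u_h}\le\alpha/2$. At the scale chosen in Step 1, $u_h\le2u+\log288\le4u$. If $C$ is large enough, (C.1) shows that all the $I_j$ are flagged, except with probability at most $Ne^{-u_h}\le\alpha/2$.

Outside these two events, the kept windows are disjoint and each contains a change-point, so $\hat N\le N$. Each $I_j$ meets a kept window that is no longer than $I_j$. Any change-point in that window is at distance less than $\delta$ from $r_j$, and so equals $r_j$. Thus each $r_j$ lies alone in a kept window of length at most $\delta/2$, which proves (i).

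**Step 3: proof of (ii).** On $\{1,\dots,4\delta\}$, define
$$\phi_t=\delta^{-1/2}\,1\{\delta<t\le2\delta\}\ \text{ in (S1)},\qquad\phi_t=\delta^{-3/2}(\delta-|t-2\delta|)_+\ \text{ in (S2)}.$$
In both cases $\sum_t\phi_t^2\le1$. The interval $(0,T]$ contains $M=\lfloor T/(4\delta)\rfloor\ge T/(8\delta)$ disjoint blocks of length $4\delta$. Choose one uniformly at random, and draw $\theta$ from the law in (C.2). Let the signal equal $\kappa\phi_t\theta$ on that block and zero elsewhere. It belongs to $\mathcal F(\Theta,\delta,\kappa)$ and has $N>0$. The zero signal also belongs to the class.

Signals on different blocks are orthogonal. Hence the likelihood ratio of this mixture against the zero signal has second moment at most $1+e^{u/10}/M$. If $\tilde N$ were correct with probability at least $1-\alpha$ throughout the class, Cauchy–Schwarz applied to the event $\{\tilde N>0\}$ would give $9/16\le\alpha(1+e^{u/10}/M)$. This implies
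$$e^{u/10}\ge\frac{5M}{16\alpha}\ge\frac5{128}\,e^u,$$
which is false because $e^u\ge40$. ∎
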